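\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\h{{\mathcal H}}
\def\gA{{\mathfrak A}}
\def\Tr{\operatorname{Tr}}
\def\Ad{\operatorname{Ad}}
\def\diag{\operatorname{diag}}
\def\ceff{c_{\mathrm{eff}}}
\def\geo{\varphi_{\mathrm{geo}}}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Conformal covariance and the Cardy bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every diffeomorphism covariant local net on the circle with central charge $c$ satisfies $\Tr e^{-\beta L_0}\le e^{\pi^2c/(6\beta)}$ for {\it all} $\beta>0$. As $\beta\to0$, the quotient of the two sides tends to $\mu^{-1/2}$, where $\mu\in[1,\infty]$ is the two-interval index. Thus the constants in the bound are optimal, and the vacuum character decides whether the net is completely rational.

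We also show that in a sector of finite statistical dimension $d$ the trace is at most $d$ times the vacuum one, and we prove the Kac--Wakimoto formula for all completely rational nets.
\end{abstract}

\section{Introduction}

Several conditions in algebraic quantum field theory express that a bounded region contains few degrees of freedom. A qualitative one is the {\it split property}. The {\it nuclearity} conditions \cite{BW} are stronger, and for chiral theories they follow from the {\it trace class condition}
\[
Z(\beta):=\Tr e^{-\beta L_0}<\infty\qquad(\beta>0)
\]
on the conformal Hamiltonian \cite{BDL}. For thermodynamic purposes one needs still more, namely control of the growth of $Z(\beta)$ as $\beta\to0$.

M\"obius covariance alone implies none of this. Morinelli, Tanimoto and Weiner \cite{MTW} discovered that diffeomorphism covariance does imply the split property, and they conjectured that it also implies the trace class condition, in the vacuum sector and in the other irreducible ones. Henriques and Tener \cite{HT26} have recently proved the conjecture for the vacuum sector, and Xu \cite{Xu} has used their theorem to show that the mutual information of separated intervals is finite. These results come with no estimate on $Z(\beta)$.

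There is a well-known prediction for its size. Cardy's argument \cite{Cardy} gives $\log Z(\beta)\approx\pi^2c/(6\beta)$ for small $\beta$, where $c$ is the central charge. It rests on modular invariance, which is a theorem for strongly rational vertex operator algebras \cite{Zhu}. For nets, Kawahigashi and Longo \cite{KL} derived the asymptotics of $Z$ by {\it assuming} modular invariance of the characters. To our knowledge, this assumption has not been established even for completely rational nets.

We shall prove, for every conformal net, that
\begin{equation}\label{main}
Z(\beta)\le e^{\pi^2c/(6\beta)}\quad\text{for all }\beta>0,
\qquad\text{and}\qquad
\lim_{\beta\to0}e^{-\pi^2c/(6\beta)}Z(\beta)=\mu^{-1/2}.
\end{equation}
Here $\mu$ is the two-interval index, and the limit is $0$ when $\mu=\infty$. Any net with $\mu=1$, such as the $E_8$ lattice net, shows that neither the exponent nor the prefactor $1$ in the inequality can be lowered. It follows that there are at most $e^{2\pi\sqrt{cn/6}}$ states of energy $\le n$, and that the split property holds with estimates depending on $c$ only.

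We obtain two results on charged sectors as well. If $\rho$ has finite statistical dimension $d(\rho)$, then its partition function satisfies $Z_\rho(\beta)\le d(\rho)Z(\beta)$; this settles the conjecture of \cite{MTW} for such sectors. Moreover, $Z_\rho(\beta)/Z(\beta)\to d(\rho)$ for a class of nets containing all completely rational ones. This is the Kac--Wakimoto formula \cite{KW}, of which Longo \cite{Longo} proved a local analogue.

Let us describe the argument. By an identity of Buchholz, D'Antoni and Longo \cite{BDL}, the operator $e^{-\beta L_0}$ is {\it completely positive} with respect to the algebra of a half-circle. The split property makes this algebra hyperfinite, and so a completely positive trace class operator has nonnegative trace. This yields a form of reflection positivity on the torus, a weak substitute for Cardy's exchange of space and time. Applied to the stress-energy tensor, it gives
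\[
-\frac{d}{d\beta}\log Z(\beta)\le\frac{\pi^2c}{6\beta^2}+\frac c{24}.
\]
Integration leaves an unknown constant, which depends on the net. To remove it we place fields at the $k$-th roots of unity and compare the numbers of zeros and poles of their correlation function. The result is $Z(\beta)^k\le2Z(\beta/k)$, which carries the asymptotic bound over to every fixed $\beta$. This step is similar in spirit to the polynomial method used for integral lattices in \cite{RSD}.

For the limit in \eqref{main} we pass from Gibbs states on the circle to thermal states on the line, as in \cite{BDL}. We identify the limit state, and then apply the Kac--Wakimoto formula to the twisted sector of Longo and Xu \cite{LX}. The use of this sector to make $\mu$ appear goes back to \cite{KL}. The work of Henriques and Tener is an input throughout: we do not give a new proof that $Z(\beta)$ is finite.

Section \ref{prelim} collects the results we rely on. Sections \ref{cp} and \ref{energy} lead to the energy inequality, and Section \ref{roots} compares different temperatures. The bound is proved in Section \ref{bound} and extended to sectors in Section \ref{sectors}. Section \ref{limit} deals with the limit $\beta\to0$, and Section \ref{outlook} lists what remains open.

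\section{Preliminaries}\label{prelim}

A \textbf{conformal net} $(\A,U,\Omega)$ is a local, diffeomorphism covariant, positive energy net of von Neumann algebras on $S^1$ with a unique vacuum, as defined in \cite[Section 2]{MTW}. We assume that its Hilbert space $\h$ is not one-dimensional, and write $\omega$ for the vacuum state. We freely use the Reeh--Schlieder property, Haag duality and the Bisognano--Wichmann property $\Delta_I^{it}=U(\Lambda_I(-2\pi t))$, where $\Lambda_I$ denotes the dilations of $I$.

By the split property \cite{MTW}, $\h$ is separable and each $\A(I)$ is a hyperfinite factor of type $\mathrm{III}_1$. The \textbf{index} $\mu$ is that of $\A(E)\subset\A(E')'$, where $E$ is a union of two intervals with disjoint closures. It is finite exactly when $\A$ is completely rational \cite{LX,MTW}.

We regard functions on $S^1$ as periodic functions of the angle $\theta$. The stress-energy tensor is $T(f)=\sum_n\hat f_nL_n$, where $\hat f_n=\frac1{2\pi}\int_0^{2\pi}fe^{-in\theta}d\theta$ and
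\[
[L_n,L_m]=(n-m)L_{n+m}+\frac c{12}(n^3-n)\delta_{n,-m}.
\]
For smooth $f$, the operator $T(f)(1+L_0)^{-1}$ is bounded. For real $f$, the group $e^{itT(f)}$ implements the flow of $f\partial_\theta$. Diffeomorphisms preserve the space $C^\infty(L_0)$ of smooth vectors.

Let $I_+$ and $I_-$ be the half-circles $0<\theta<\pi$ and $-\pi<\theta<0$. Put $M=\A(I_-)$, with modular operator $\Delta$ and modular conjugation $J$. The latter implements the reflection $\theta\mapsto-\theta$ on the net and on the M\"obius group. The extension of $U$ to the diffeomorphism group is unique (see \cite{CW} and \cite[Section 6]{CKLW}), so $J$ implements the reflection there too. Hence
\begin{equation}\label{JT}
JT(f)J=T(\check f),\qquad \check f(\theta)=f(-\theta),
\end{equation}
for real $f$. No additive constant appears, since both sides have vacuum expectation zero.

Let $g_s$ be the M\"obius transformations which read $x\mapsto e^{-s}x$ in a real line picture where $I_-=(-1,1)$. For $s>0$ we have \cite[Section 3]{BDL}
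\begin{equation}\label{BDLid}
\Delta^{1/4}U(g_s)\Delta^{-1/4}\subset e^{-sL_0}.
\end{equation}
The same holds in every positive energy representation of the universal cover of the M\"obius group, if $\Delta$ is defined there by the Bisognano--Wichmann formula.

We need two theorems of Henriques and Tener here. A third is recalled in Section \ref{limit}.
\begin{itemize}
\item[(H1)] $Z(\beta)<\infty$ for all $\beta>0$ \cite[Theorem B]{HT26}.
\item[(H2)] The space $V=\bigoplus_{n\ge0}V_n$, with $V_n=\ker(L_0-n)$, is a unitary vertex operator algebra \cite[Theorem A]{HT25}.
\end{itemize}

Representations of $\A$ are taken on separable Hilbert spaces. Each is equivalent to a representation $\rho$ on $\h$ localized in any given interval $I$. Its \textbf{dimension} $d(\rho)\in[1,\infty]$ is the square root of the minimal index of $\rho(\A(I))\subset\A(I)$.
\begin{itemize}
\item[(R1)] $\rho$ is diffeomorphism covariant, so conjugation by a diffeomorphism does not change its class. Applying $\rho$ to localized diffeomorphisms gives a positive energy representation $U_\rho$ of the universal cover of the M\"obius group \cite{DFK,Weiner,Hen}. In particular, let $k_t$ be a one-parameter M\"obius subgroup. Let $f$ be a real smooth function, supported in some interval, whose flow agrees with $k_t$ near $\overline I$ for $|t|\le t_0$. Then
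\[
U_\rho(k_t)U(k_t)^*=\rho(e^{itT(f)})\,e^{-itT(f)}\qquad(|t|\le t_0).
\]
We write $L_0^\rho$ for the conformal Hamiltonian of $U_\rho$, and set $Z_\rho(\beta)=\Tr e^{-\beta L_0^\rho}$ and $\Delta_\rho^{it}=U_\rho(\Lambda_I(-2\pi t))$.
\item[(R2)] Let $\rho$ be irreducible with $d(\rho)<\infty$, and let $\Phi$ be its standard left inverse. Then $\Delta_\rho=d(\rho)\Delta_{\omega\circ\Phi,\omega}$, a multiple of the relative modular operator for $\A(I)$. For a M\"obius transformation $g$ with $gI\subset I$, we have $\Phi\circ\Ad U_\rho(g)=\Ad U(g)\circ\Phi$ on $\A(I)$. See \cite{GL} and \cite[Section 2]{Longo}.
\item[(R3)] The fixed point net $\D$ of $\A\otimes\A$ under the flip is conformal, with central charge $2c$. It has a representation $\tau$ on $\h$ with $L_0^\tau=\frac12L_0+\frac c{16}$ and $d(\tau)=2\sqrt\mu$, whether or not $\mu$ is finite \cite{LX,KL}.
\end{itemize}

Finally, let $\omega_\beta=Z(\beta)^{-1}\Tr(e^{-\beta L_0}\,\cdot\,)$ be the Gibbs state and $E(\beta)=\omega_\beta(L_0)$. We set
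\begin{equation}\label{defs}
\kappa(\beta)=e^{c\beta/24-\pi^2c/(6\beta)}Z(\beta),\qquad
\delta(\beta)=\beta^2(\log\kappa)'(\beta)=\frac{\pi^2c}6+\frac{c\beta^2}{24}-\beta^2E(\beta).
\end{equation}

\section{Traces of completely positive operators}\label{cp}

Let $N$ be a von Neumann algebra in standard form on $\mathcal K$, with conjugation $J_N$; see \cite{Tak}. Then $N\otimes M_n(\CC)$ is in standard form on $\mathcal K\otimes M_n(\CC)$, with a self-dual natural cone. A bounded operator $S$ between two standard forms is \textbf{completely positive} if $S\otimes1$ maps the natural cone into the natural cone for every $n$. This notion is familiar from the theory of quantum Markov semigroups, cf.\ \cite{Cip}.

Sums and products of completely positive operators are completely positive. So are adjoints, by self-duality. There are two basic examples.
\begin{itemize}
\item[(a)] The operators $aJ_NaJ_N$ with $a\in N$.
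\item[(b)] Bounded operators satisfying $S\Delta_\xi^{1/4}x\xi=\Delta_\xi^{1/4}\Psi(x)\xi$ for $x\in N$. Here $\xi$ is a cyclic vector in the cone and $\Psi:N\to N$ is a completely positive map.
\end{itemize}
For (b), recall that the $n$-th cone is the closure of $(\Delta_\xi^{1/4}\otimes1)(N\otimes M_n(\CC))_+(\xi\otimes1)$. If $\Psi$ is an endomorphism preserving the state given by $\xi$, then the formula in (b) always defines a contraction. This follows by interpolation, as $x\xi\mapsto\Psi(x)\xi$ preserves both $\|\cdot\|$ and $\|\Delta_\xi^{1/2}\cdot\|$.

For $s>0$, $\gamma_s=\Ad U(g_s)$ is an endomorphism of $M$. Thus \eqref{BDLid} and (b) show that $e^{-sL_0}$ {\it is completely positive with respect to} $M$.

\begin{lemma}\label{trace}
Let $N$ be the hyperfinite factor of type $\mathrm{III}_1$, and let $S,S'$ be completely positive operators on its standard form.
\begin{enumerate}
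\item If $S$ is of trace class, then $\Tr S\ge0$.
\item If $S'-S$ is completely positive and $S'$ is Hilbert--Schmidt, then so is $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the uniqueness theorem of Connes and Haagerup \cite{Haa}, $N$ is an infinite tensor product of matrix algebras with respect to faithful states. Let $N_m$ be the product of the first $m$ of them. Let $W_m:L^2(N_m)\to\mathcal K$ be the isometry which tensors with the product vector of the remaining factors. It is completely positive, and the finite rank projections $p_m=W_mW_m^*$ tend strongly to $1$.

The operator $W_m^*SW_m$ is a completely positive map on a matrix algebra, so it has the form $\eta\mapsto\sum_ia_i\eta a_i^*$. Its trace is $\sum_i|\Tr a_i|^2$. Hence $\Tr(Sp_m)\ge0$, and the first claim follows as $m\to\infty$.

For the second, $S'^*S'-S^*S=S'^*(S'-S)+(S'-S)^*S$ is completely positive. Therefore $\Tr(S^*Sp_m)\le\Tr(S'^*S'p_m)\le\|S'\|_2^2$ for all $m$.
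\end{proof}

\section{A bound on the thermal energy}\label{energy}

Fix $\beta>0$ and put $\nu=2\pi/\beta$. For bounded $x,y$ we define
\[
Q(x,y)=\frac1{\beta Z(\beta)}\int_0^\beta e^{i\nu u}\,\Tr\big(e^{-(\beta-u)L_0}\,x\,e^{-uL_0}\,y\big)\,du .
\]
H\"older's inequality gives $|Q(x,y)|\le\|x\|\|y\|$. In an orthonormal basis with $L_0e_j=E_je_j$,
\begin{equation}\label{Qsum}
Q(x,y)=\frac1{\beta Z(\beta)}\sum_{j,k}x_{jk}\,y_{kj}\,\frac{e^{-\beta E_j}-e^{-\beta E_k}}{E_k-E_j-i\nu}.
\end{equation}
This sum converges absolutely also when $x$ or $y$ is a smeared stress-energy tensor, and we use it as the definition of $Q$ in that case.

\begin{lemma}[Reflection positivity]\label{RP}
The sesquilinear form $(a,b)\mapsto Q(a,JbJ)$ is positive semidefinite on $M+\CC\,T(f)$, for every real smooth $f$ supported in $I_-$.
\end{lemma}
\begin{proof}
First let $a\in M$, and put $F(u)=\Tr(e^{-(\beta-u)L_0}ae^{-uL_0}JaJ)$. Since $a$ and $JaJ$ commute, $F$ is a continuous function on $\RR/\beta\ZZ$. We claim that it is positive definite.

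Take $0\le t_1<\dots<t_n<\beta$ and $c_1,\dots,c_n\in\CC$, and let $N=M\otimes M_n(\CC)$. Let $A_l\in N$ be the diagonal matrix with $c_la$ in place $l$ and $1$ in the other places. Put $P_l=A_lJ_NA_lJ_N$. The operator
\[
e^{-(\beta-t_n)L_0}P_n\,e^{-(t_n-t_{n-1})L_0}P_{n-1}\cdots P_1\,e^{-t_1L_0}
\]
on $\h\otimes M_n(\CC)$ is completely positive and of trace class. It preserves each subspace $\h\otimes e_{jk}$. There it acts as the evolution $e^{-\beta L_0}$ with $c_ja$ inserted at time $t_j$ and $\bar c_kJaJ$ inserted at time $t_k$. Its trace is thus $\sum_{j,k}c_j\bar c_kF(t_j-t_k)$, which is nonnegative by Lemma \ref{trace}. This proves the claim. The Fourier coefficients of $F$ are therefore nonnegative, and in particular $Q(a,JaJ)\ge0$.

Now approximate $T(f)$ by $a_m=-im(e^{iT(f)/m}-1)\in M$. The vectors $a_me_j$ and $a_m^*e_j$ converge to $T(f)e_j$, and their norms are at most $C(1+E_j)$. We may thus pass to the limit in \eqref{Qsum} by dominated convergence.
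\end{proof}

The second part of the next proposition will be needed only in Section \ref{limit}.

\begin{proposition}\label{energyprop}
For every $\beta>0$ the following hold.
\begin{enumerate}
\item $\delta(\beta)\ge0$, that is, $E(\beta)\le\dfrac{\pi^2c}{6\beta^2}+\dfrac c{24}$.
\item Let $I\subset I_+$ and $y\in\A(I)$. If $H$ is a real smooth function equal to $\beta e^{-\nu\theta}$ on $I$, then
\[
\Big|\frac d{dt}\,\omega_\beta\big(\Ad e^{itT(H)}(y)\big)\Big|_{t=0}\Big|\le\sqrt{2\delta(\beta)}\;\|y\|.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a smooth $f\ge0$ supported in $I_-$ with $\int_{-\pi}^0e^{\nu\theta}f\,d\theta=\beta^2$, and set
\[
G(\theta)=\int_0^\infty e^{-\nu u}f(\theta-u)\,du .
\]
Then $\hat f_n/(n-i\nu)=i\hat G_n$. On $I_+$ we have $G(\theta)=\alpha\beta^2e^{-\nu\theta}$, where $\alpha=(1-e^{-2\pi\nu})^{-1}\ge1$. Only the mode $n=E_k-E_j$ contributes to $T(f)_{jk}$, so \eqref{Qsum} becomes
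\begin{equation}\label{ward}
Q(T(f),y)=\frac i\beta\,\omega_\beta([T(G),y]).
\end{equation}
For bounded $y$, the right-hand side is understood with the commutator moved onto the density matrix.

The Virasoro relations give $\omega_\beta([L_n,L_m])=p(n)\delta_{n,-m}$, where
\begin{equation}\label{poly}
p(n)=2nE(\beta)+\frac c{12}(n^3-n).
\end{equation}
On the support of $\check f$ we have $p(-i\partial_\theta)G=p(i\nu)G$. Moreover $ip(i\nu)=4\pi\delta(\beta)/\beta^3$ and $\int\check fG\,d\theta=\alpha\beta^4$. Hence
\[
Q(T(f),T(\check f))=\frac{i}{2\pi\beta}\int_0^{2\pi}\check f\;p(-i\partial_\theta)G\,d\theta=2\alpha\,\delta(\beta).
\]
By \eqref{JT} and Lemma \ref{RP} this number is nonnegative, which is the first claim.

For the second, $G-\alpha\beta H$ vanishes on $I$, so its flow acts trivially on $y$. Thus \eqref{ward} reads $Q(T(f),y)=i\alpha\,\omega_\beta([T(H),y])$. Since $JyJ\in M$, the Cauchy--Schwarz inequality for the form of Lemma \ref{RP} gives
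\[
\alpha^2\,|\omega_\beta([T(H),y])|^2\le2\alpha\,\delta(\beta)\,\|y\|^2.\qedhere
\]
\end{proof}

By \eqref{defs}, the function $\kappa$ is nondecreasing. In particular, $\kappa_0:=\lim_{\beta\to0}\kappa(\beta)$ exists and is finite.

\section{Fields at the roots of unity}\label{roots}

We now use the vertex operator algebra $V$ of (H2). Write $V_{\le n}$ for the sum of the weight spaces of weight at most $n$, and likewise for $V^{\otimes k}$.

For $u\in V$ put $\phi(u,z)=Y(z^{L_0}u,z)$ and $u^\star=e^{L_1}(-1)^{L_0}\Theta u$, where $\Theta$ is the PCT operator. The map $\star$ is an antilinear involution preserving each $V_{\le n}$. We let it act factorwise on $V^{\otimes k}$. Unitarity and covariance take the form
\begin{equation}\label{phi}
\phi(u,z)^\dagger=\phi(u^\star,1/\bar z),\qquad t^{L_0}\phi(u,z)t^{-L_0}=\phi(u,tz).
\end{equation}

Recall from \cite{FHL} that the matrix elements $\<v,\phi(u_1,z_1)\cdots\phi(u_m,z_m)\Omega\>$ extend to rational functions, symmetric in the pairs $(u_a,z_a)$. We always read them in this sense. If each $u_a$ has weight $d_a$, the common denominator can be taken to be
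\begin{equation}\label{denom}
\prod_{a<b}(z_a-z_b)^{d_a+d_b},
\end{equation}
because $(u_a)_{(j)}u_b$ has negative weight, and so vanishes, for $j\ge d_a+d_b$.

\begin{proposition}\label{count}
For all integers $k\ge1$ and $n\ge0$, we have $\dim(V^{\otimes k})_{\le n}\le2\dim V_{\le kn}$.
\end{proposition}
\begin{proof}
Let $\zeta=e^{2\pi i/k}$. Define a linear map $\Psi=(\Psi_m)_m:V^{\otimes k}\to\prod_mV_m$ by
\[
\Psi(u_1\otimes\dots\otimes u_k)=\phi(u_1,\zeta)\phi(u_2,\zeta^2)\cdots\phi(u_k,\zeta^k)\Omega .
\]

We first show that $\Psi$ is injective. Up to a graded automorphism of the vector space $V^{\otimes k}$, it is the map $\Psi'$ defined by the same formula with $Y$ in place of $\phi$. Suppose that $\Psi'(w)=0$, and let $a,v\in V$. The rational function $z\mapsto\<v,Y(a,z)\Psi'(w)\>$ has zero Laurent expansion in $|z|>1$, so it vanishes identically. By associativity, its Laurent coefficients at $z=\zeta^j$ are the numbers $\<v,\Psi'(w')\>$, where $w'$ arises from $w$ by applying a mode of $a$ to the $j$-th tensor factor. Hence $\ker\Psi'$ is an ideal of $V^{\otimes k}$, and it does not contain the vacuum. A unitary vertex operator algebra with one-dimensional weight zero space is simple \cite[Proposition 5.3]{CKLW}. Thus $\ker\Psi'=0$.

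Next take $w\in(V^{\otimes k})_{\le n}$ with $w^\star=w$, and consider
\[
F(t)=\sum_{m\ge0}\|\Psi_m(w)\|^2\,t^m .
\]
By \eqref{phi}, this is the expansion at $t=0$ of a rational function: the vacuum correlation function of one copy of $w$ at the points $\zeta^j$ and another at the points $t\zeta^j$. Rescaling all points by $t^{-1}$ and exchanging the two copies, we get $F(t)=F(1/t)$. So $F$ is regular at $0$ and at $\infty$, and its poles lie at $k$-th roots of unity.

At such a root the $2k$ points collide in $k$ disjoint pairs. By \eqref{denom}, the order of the pole is at most the sum of all $2k$ weights, hence at most $2n$. Therefore $F$ has at most $2kn$ poles, counted with multiplicity.

If $\Psi_m(w)=0$ for all $m\le kn$, then $F$ has zeros of order greater than $kn$ both at $0$ and at $\infty$. This forces $F=0$, and then $w=0$. We have shown that $w\mapsto(\Psi_m(w))_{m\le kn}$ is an injective real linear map from the $\star$-fixed part of $(V^{\otimes k})_{\le n}$ into $V_{\le kn}$. A comparison of real dimensions finishes the proof.
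\end{proof}

\begin{corollary}\label{super}
$Z(\beta)^k\le2Z(\beta/k)$ for all $\beta>0$ and all integers $k\ge1$.
\end{corollary}
\begin{proof}
With $q=e^{-\beta}$,
\[
Z(\beta)^k=(1-q)\sum_nq^n\dim(V^{\otimes k})_{\le n}\le2(1-q)\sum_nq^n\dim V_{\le kn}=2\sum_mq^{\lceil m/k\rceil}\dim V_m .
\]
The last expression is at most $2Z(\beta/k)$.
\end{proof}

\section{The Cardy bound}\label{bound}

\begin{theorem}\label{cardy}
For every conformal net the limit $\ceff:=\frac6{\pi^2}\lim_{\beta\to0}\beta\log Z(\beta)$ exists, and
\[
\Tr e^{-\beta L_0}\le e^{\pi^2\ceff/(6\beta)}\le e^{\pi^2c/(6\beta)}\qquad\text{for all }\beta>0 .
\]
\end{theorem}
\begin{proof}
Fix $\beta$. For $\beta'\le\beta$ and $k=\lfloor\beta/\beta'\rfloor$, Corollary \ref{super} gives $Z(\beta')\ge Z(\beta/k)\ge\frac12Z(\beta)^k$. Hence
\[
\liminf_{\beta'\to0}\beta'\log Z(\beta')\ge\beta\log Z(\beta).
\]
As $\beta$ was arbitrary, the limit exists and equals $\sup_\beta\beta\log Z(\beta)$. By Proposition \ref{energyprop} we have $\kappa(\beta')\le\kappa(1)$ for $\beta'\le1$, so the limit is at most $\pi^2c/6$.
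\end{proof}

Note that $\ceff<c$ can occur: the Virasoro nets with $c>1$ have $\ceff=1$.

Optimizing over $\beta$ in $\dim V_{\le n}\le e^{\beta n}Z(\beta)$ gives Cardy's formula as an upper bound, with no error term.

\begin{corollary}
$\dim V_{\le n}\le e^{2\pi\sqrt{cn/6}}$ for every $n\ge0$.
\end{corollary}

We also obtain a quantitative form of the theorem of \cite{MTW}. Let $I_a,I_b$ be intervals with disjoint closures. There is a unique $s>0$ such that some M\"obius transformation takes $I_b'$ to $I_-$ and $I_a$ to $g_sI_-$.

\begin{corollary}
The map $\A(I_a)\ni x\mapsto\Delta_{I_b'}^{1/4}x\Omega$ has nuclear norm at most $e^{\pi^2c/(6s)}$. On $\A(I_a)\vee\A(I_b)$, the vacuum state and the product vacuum state satisfy
\[
\tfrac12\|\omega-\omega\otimes\omega\|^2\le S(\omega\,\|\,\omega\otimes\omega)\le\frac{\pi^2c}{12s},
\]
where $S(\cdot\|\cdot)$ is the relative entropy.
\end{corollary}
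\begin{proof}
By \eqref{BDLid}, the map is unitarily equivalent to a contraction followed by $e^{-sL_0}$, so its nuclear norm is at most $Z(s)$. The relative entropy is at most $\log Z(2s)$ by \cite[Theorem 1.1]{Xu}. Now use Theorem \ref{cardy} and Pinsker's inequality.
\end{proof}

\section{Sectors of finite dimension}\label{sectors}

The Pimsner--Popa inequality is a statement about completely positive maps, so Lemma \ref{trace} turns it into an inequality between traces.

\begin{theorem}\label{sectorthm}
If $\rho$ is a representation of a conformal net and $d(\rho)<\infty$, then
\[
\Tr e^{-\beta L_0^\rho}\le d(\rho)\Tr e^{-\beta L_0}\qquad\text{for all }\beta>0 .
\]
\end{theorem}
\begin{proof}
Both sides are additive in $\rho$, so we may take $\rho$ irreducible and localized in $I_-$. Put $d=d(\rho)$ and $s=\beta/2$. Since $g_sI_-\subset I_-$, Haag duality shows that $z=U_\rho(g_s)U(g_s)^*$ lies in $M$.

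Fix $n\ge1$ and let $N=M\otimes M_{n+1}(\CC)$, with matrix indices $0,\dots,n$. For $x\in M$ and $X\in N$ define
\begin{gather*}
\sigma(x)=\diag(\rho(x),x,\dots,x),\qquad
\tilde\Phi(X)=\frac1{n+d}\Big(d\,\Phi(X_{00})+\sum_{j=1}^nX_{jj}\Big),\\
\tilde\gamma=\Ad\diag(z,1,\dots,1)\circ(\gamma_s\otimes\mathrm{id}).
\end{gather*}
Then $\mathsf E=\sigma\circ\tilde\Phi$ is the minimal conditional expectation of $N$ onto $\sigma(M)$. Its index is $\lambda=(n+d)^2$, so $\lambda\mathsf E-\mathrm{id}$ is a completely positive map \cite{PP,Kos}. Covariance and (R2) give $\tilde\gamma\sigma=\sigma\gamma_s$ and $\tilde\Phi\tilde\gamma=\gamma_s\tilde\Phi$. In particular, $\tilde\gamma$ preserves the faithful state $\psi=\omega\circ\tilde\Phi$.

Work in the GNS representation of $\psi$, with cyclic vector $\xi$. Let $S$ and $e$ be the operators associated with $\tilde\gamma$ and $\mathsf E$ by example (b) of Section \ref{cp}. Both $S$ and $\lambda e-1$ are completely positive. By Takesaki's theorem, $e$ is the projection onto the closure of $\sigma(M)\xi$, and it commutes with $\Delta_\xi$. Its range is a copy of $\h$, on which $\Delta_\xi$ acts as $\Delta$ and $S$ acts as $e^{-sL_0}$. Hence $\|Se\|_2^2=Z(\beta)$.

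Since $\lambda Se-S$ is completely positive, the second part of Lemma \ref{trace} shows that $S$ is Hilbert--Schmidt. The first part, applied to $S^*S(\lambda e-1)$, then gives
\begin{equation}\label{HS}
\|S\|_2^2\le\lambda\Tr(S^*Se)=(n+d)^2Z(\beta).
\end{equation}

On the other hand, $S$ preserves each of the mutually orthogonal subspaces $\h_{jk}=\overline{(M\otimes e_{jk})\xi}$. For $k\ge1$, identify $\h_{jk}$ with $\h$ by $(x\otimes e_{jk})\xi\mapsto(n+d)^{-1/2}x\Omega$. If also $j\ge1$, then $S$ acts there as $e^{-sL_0}$. On $\h_{0k}$, the operator $\Delta_\xi$ becomes $\Delta_\rho$ by (R2), and $\tilde\gamma$ sends $x\Omega$ to $z\gamma_s(x)\Omega=U_\rho(g_s)x\Omega$. So $S$ acts there as $e^{-sL_0^\rho}$, by \eqref{BDLid} for $U_\rho$. Finally, $S$ commutes with $J_N$, which exchanges $\h_{0k}$ and $\h_{k0}$. Thus \eqref{HS} implies
\[
n^2Z(\beta)+2nZ_\rho(\beta)\le(n+d)^2Z(\beta).
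\]
Subtract $n^2Z(\beta)$, divide by $2n$, and let $n\to\infty$.
\end{proof}

\section{The high temperature limit}\label{limit}

Identify $S^1\setminus\{-1\}$ with $\RR$ by the Cayley transform. For bounded intervals $K\subset\RR$ we write $\gA(K)$ for the local algebras, and $T_\RR(F)$, $F\in C_c^\infty(\RR)$, for the stress-energy tensor in this picture. An orientation preserving smooth embedding $h$ of a neighbourhood of $\overline K$ into $S^1$ induces an isomorphism $h_*:\gA(K)\to\A(hK)$. It is implemented by any diffeomorphism which agrees with $h$ near $\overline K$.

We use the embeddings $h_\beta(x)=e^{i\beta x}\in S^1$ and $h_\infty(x)=e^{2\pi x}\in\RR_+$, and put
\[
\varphi_\beta=\omega_\beta\circ h_{\beta*},\qquad\geo=\omega\circ h_{\infty*}.
\]
The state $\varphi_\beta$ is defined on any given $\gA(K)$ once $\beta$ is small. The \textbf{geometric state} $\geo$ is a locally normal KMS state for translations at inverse temperature $1$. If $\A$ is completely rational, it is the only one, by the main theorem of \cite{CLTW}.

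The transformation law of the stress-energy tensor gives
\[
h_{\beta*}T_\RR(F)=T(F_\beta)-\frac{c\beta^2}{48\pi}\int F,\qquad F_\beta(\theta)=\beta F(\theta/\beta),
\]
and
\begin{equation}\label{means}
\varphi_\beta(T_\RR(F))=\Big(\frac{\pi c}{12}-\frac{\delta(\beta)}{2\pi}\Big)\int F,\qquad
\geo(T_\RR(F))=\frac{\pi c}{12}\int F .
\end{equation}

\begin{lemma}\label{moments}
The numbers $\varphi_\beta(T_\RR(F)^*T_\RR(F))$ stay bounded as $\beta\to0$, uniformly for $F$ in bounded subsets of $C_c^\infty(\RR)$.
\end{lemma}
\begin{proof}
Let $f=F_\beta$. Rotation invariance gives $\omega_\beta(T(f)^*T(f))=\sum_n|\hat f_n|^2\omega_\beta(L_{-n}L_n)$, and we have $|\hat f_n|\le C\beta^2(1+|\beta n|)^{-3}$. For $n\ne0$, cyclicity of the trace and \eqref{poly} give
\[
\omega_\beta(L_{-n}L_n)=\frac{p(n)}{e^{\beta n}-1}\le C\beta^{-3}(1+|\beta n|)^3,
\]
where we used $E(\beta)\le C\beta^{-2}$. These terms have a bounded sum.

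For $n=0$, the probability of the event $L_0\ge r$ in the state $\omega_\beta$ is at most $e^{-\beta r/2}Z(\beta/2)$. By Theorem \ref{cardy}, this implies $\omega_\beta(L_0^2)\le C\beta^{-4}$.
\end{proof}

To show that limits of the $\varphi_\beta$ are locally normal, we use the annulus operators of Henriques and Tener. Let $0\le b<1$ be a smooth function on $S^1$ supported in an interval $\tilde K$. For $0\le s\le1$, let $D_s=\{re^{i\theta}:0\le r\le1-sb(\theta)\}$. Each smooth closed disc $D$ has a vacuum Hilbert space $\h(D)$ and a vacuum vector $\Omega_D$, and the algebras of the intervals in $\partial D$ act normally on $\h(D)$.
\begin{itemize}
\item[(H3)] The annuli between $\partial D_s$ and $S^1$ are represented by uniformly bounded operators $B_s$ on $\h$. They satisfy $B_0=1$ and $\frac d{ds}B_s\xi=B_sT(X_s)\xi$ for $\xi\in C^\infty(L_0)$, where $X_s$ is a smooth family of complex functions supported in $\tilde K$ \cite{HTann}.

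Up to a nonzero scalar and a unitary factor on the right, $B_s$ is the map $\h(D_s)\to\h$ determined by $y\Omega_{D_s}\mapsto y\Omega$, for $y\in\A(\tilde K')$ \cite[Sections 4.4 and 5]{HT25}.

Let $D$ be a smooth closed subdisc of the unit disc, disjoint from $D_s$, with $\overline K\subset\partial D\cap S^1$. Then $\|xy\Omega\|\le C\|x\Omega_D\|\|y\Omega_{D_s}\|$ for $x\in\A(K)$ and $y\in\A(\tilde K')$. This is a special case of \cite[Theorem A]{HT26}.
\end{itemize}

\begin{lemma}\label{compact}
Every sequence $\beta\to0$ has a subsequence along which $\varphi_\beta$ converges pointwise on all $\gA(K)$. The limit is a locally normal KMS state for translations at inverse temperature $1$.
\end{lemma}
\begin{proof}
Given $K$, choose a larger bounded interval $\tilde K$ and a function $b$ as above with $b>0$ on $\overline K$. For each $s>0$ there is a disc $D$ as in (H3). By the Reeh--Schlieder property, (H3) then gives
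\[
\|xB_s\|\le C_s\|x\Omega_D\|\qquad(x\in\gA(K)).
\]

Extend $\varphi_\beta$ from $\gA(\tilde K)$ to $B(\h)$ as $\omega_\beta\circ\Ad U(\gamma)$, where $\gamma$ is a diffeomorphism agreeing with $h_\beta$ near the closure of $\tilde K$. This extension is a mixture of states given by smooth vectors. For smooth $\xi$ we have $\|(B_s-1)\xi\|\le C\int_0^s\|T(X_r)\xi\|\,dr$. Lemma \ref{moments} therefore gives $\varphi_\beta((B_s-1)^*(B_s-1))\le C^2s^2$, with $C$ independent of $s$ and of small $\beta$. Writing $x=xB_s+x(1-B_s)$, we obtain
\[
\varphi_\beta(x^*x)^{1/2}\le C_s\|x\Omega_D\|+Cs\|x\|\qquad(x\in\gA(K)).
\]
As $s$ is arbitrary, the $\varphi_\beta$ are equicontinuous for the strong topology on the unit ball of $\gA(K)$. This ball is strongly separable. A diagonal argument now gives a convergent subsequence, whose limit $\varphi$ is locally normal.

Denote the translations by $\alpha_t$. The map $h_{\beta*}$ carries $\alpha_t$ to $\Ad e^{it\beta L_0}$, so $\varphi$ is translation invariant. For local $x,y$, the function
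\[
t\mapsto\omega_\beta\big(h_{\beta*}(x)\Ad e^{it\beta L_0}(h_{\beta*}(y))\big)
\]
extends analytically to the strip $0<\operatorname{Im}t<1$, where it is bounded by $\|x\|\|y\|$. Its two boundary values converge pointwise to $\varphi(x\alpha_t(y))$ and $\varphi(\alpha_t(y)x)$. These functions are continuous by local normality. Dominated convergence in the Poisson formula for the strip gives the KMS condition.
\end{proof}

\begin{proposition}\label{geom}
The following are equivalent, and they hold if $\mu<\infty$.
\begin{enumerate}
\item $\ceff=c$.
\item $\delta(\beta)\to0$ as $\beta\to0$.
\item $\varphi_\beta\to\geo$ pointwise on all $\gA(K)$ as $\beta\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Condition 2 says that $\beta^2E(\beta)\to\pi^2c/6$, and integration gives condition 1. Conversely, convexity of $\log Z$ gives
\[
E(\beta)\ge\frac{\log Z(\beta)-\log Z((1+\varepsilon)\beta)}{\varepsilon\beta}\qquad(\varepsilon>0).
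\]
So condition 1 implies $\liminf\beta^2E(\beta)\ge\pi^2c/6$. Since $\delta\ge0$, condition 2 follows.

Assume condition 3, and let $F$ be real. Then $T_\RR(F)$ converges in distribution, and its second moments are bounded by Lemma \ref{moments}. Hence its mean converges, and \eqref{means} gives condition 2.

Assume condition 2, and let $\varphi$ be a limit as in Lemma \ref{compact}. Take $y\in\gA((0,R))$. For $t\ge0$, let $y_t$ be its image under the flow of the vector field $(e^{-2\pi x}-1)\partial_x$; it still belongs to $\gA((0,R))$. The map $h_\beta$ carries this vector field to $(\beta e^{-\nu\theta}-\beta)\partial_\theta$. Rotation invariance and the second part of Proposition \ref{energyprop} give
\[
|\varphi_\beta(y_t)-\varphi_\beta(y)|\le t\sqrt{2\delta(\beta)}\,\|y\|
\]
for small $\beta$. Therefore $\varphi(y_t)=\varphi(y)$.

On the other hand, $h_\infty$ carries the same vector field to $2\pi(1-x)\partial_x$, which generates a group of M\"obius dilations. Such a group converges weakly to the projection onto $\CC\Omega$ \cite{GL}. So $h_{\infty*}(y_t)\Omega\to\geo(y)\Omega$ weakly as $t\to\infty$. Since $\Omega$ is separating, $y_t\to\geo(y)1$ weakly. Local normality now gives $\varphi(y)=\geo(y)$, and translation invariance gives $\varphi=\geo$. As this holds for every limit, condition 3 follows.

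Finally, if $\mu<\infty$, then Lemma \ref{compact} and the uniqueness theorem of \cite{CLTW} give condition 3.
\end{proof}

For $d(\rho)<\infty$ the next lemma is contained in Longo's index formula \cite{Longo}. We also need it when $d(\rho)=\infty$, so we include the spatial derivative argument, which follows \cite{Longo,KL}.

\begin{lemma}\label{longo}
If $\rho$ is localized in a half-circle $I$, then $\|\Delta_\rho^{1/2}\Omega\|^2\ge d(\rho)$, where both sides may be infinite.
\end{lemma}
\begin{proof}
Put $N=\rho(\A(I))$ and $\omega_N=\omega\circ\rho^{-1}$, and let $\omega'$ be the vacuum state on $\A(I')$. The group $\Delta_\rho^{-it}$ implements the modular group of $\omega'$. Hence $\Delta_\rho=d\psi/d\omega'$ for a unique faithful normal semifinite weight $\psi$ on $\A(I)$, and $\psi(1)=\|\Delta_\rho^{1/2}\Omega\|^2$; see \cite[Chapter IX]{Tak}. We may assume that $\psi(1)<\infty$.

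The modular group of $\psi$ restricts to that of $\omega_N$ on the factor $N$. By Takesaki's theorem, $\psi=\psi(1)\,\omega_N\circ\mathsf E$ for a conditional expectation $\mathsf E:\A(I)\to N$. Let $\mathsf E^{-1}$ be the dual operator valued weight \cite{Kos}. Its defining property says that
\[
\Delta_\rho^{-1}=d\psi'/d\omega_N,\qquad\text{where }\psi'=\psi(1)^{-1}\,\omega'\circ\mathsf E^{-1}.
\]
The rotation by $\pi$ in the representation $U_\rho$ takes $(\A(I'),\omega')$ to $(N,\omega_N)$ and $\Delta_\rho$ to $\Delta_\rho^{-1}$. By uniqueness, it takes $\psi$ to $\psi'$. Thus $\psi'(1)=\psi(1)$, which means that $\mathsf E$ has index $\psi(1)^2$. This is at least the minimal index $d(\rho)^2$.
\end{proof}

\begin{theorem}[Kac--Wakimoto formula]\label{KWthm}
Suppose that $\ceff=c$, as is the case for every completely rational net. Then every representation $\rho$ satisfies
\[
\lim_{\beta\to0}\frac{\Tr e^{-\beta L_0^\rho}}{\Tr e^{-\beta L_0}}=d(\rho)\in[1,\infty].
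\]
\end{theorem}
\begin{proof}
By Theorem \ref{sectorthm}, it suffices to show that the lower limit is at least $d(\rho)$. Localize $\rho$ in $(0,1)\subset\RR$. Transporting it by $h_\beta$ and $h_\infty$ gives equivalent representations $\rho_\beta$ and $\rho_\infty$. We regard the latter as localized in the half-circle $\RR_+$.

Given $t\in\RR$, choose a real $F\in C_c^\infty(\RR)$ equal to $1$ on $[-|t|-1,|t|+2]$, and put
\[
w_t=\rho\big(e^{itT_\RR(F)}\big)\,e^{-itT_\RR(F)} .
\]
By (R1), for small $\beta$,
\[
\varphi_\beta(w_t)=\omega_\beta\big(e^{it\beta L_0^{\rho_\beta}}e^{-it\beta L_0}\big),\qquad
\geo(w_t)=\<\Omega,\Delta_{\rho_\infty}^{-it}\Omega\>.
\]
The right-hand sides are the characteristic functions $\int e^{itu}dm_\beta(u)$ and $\int e^{itu}dm(u)$ of probability measures on $\RR$. Expanding the first one in an eigenbasis of $L_0$, and using Lemma \ref{longo} for the second, we find
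\[
\int e^{-u}\,dm_\beta(u)=\frac{Z_\rho(\beta)}{Z(\beta)},\qquad
\int e^{-u}\,dm(u)=\|\Delta_{\rho_\infty}^{1/2}\Omega\|^2\ge d(\rho).
\]
By Proposition \ref{geom} and L\'evy's continuity theorem, $m_\beta\to m$ weakly. The function $e^{-u}$ is continuous and nonnegative, so its integral is lower semicontinuous under weak convergence. This gives the claim.
\end{proof}

\begin{theorem}\label{limitthm}
For every conformal net,
\[
\lim_{\beta\to0}e^{-\pi^2c/(6\beta)}\Tr e^{-\beta L_0}=\mu^{-1/2}.
\]
In particular, the net is completely rational if and only if this limit is nonzero.
\end{theorem}
\begin{proof}
The limit exists and equals $\kappa_0$, by the remark after Proposition \ref{energyprop}. For the net $\D$ and the representation $\tau$ of (R3), we have
\[
Z_\D(\beta)=\tfrac12\big(Z(\beta)^2+Z(2\beta)\big),\qquad Z_\tau(\beta)=e^{-c\beta/16}Z(\beta/2).
\]

Suppose first that $\kappa_0>0$. As $\beta\to0$,
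\[
Z_\D(\beta)\sim\tfrac12\kappa_0^2\,e^{\pi^2c/(3\beta)},\qquad Z_\tau(\beta)\sim\kappa_0\,e^{\pi^2c/(3\beta)} .
\]
The first relation shows that the effective central charge of $\D$ equals its central charge $2c$. Theorem \ref{KWthm}, applied to $\D$, then gives $2/\kappa_0=d(\tau)=2\sqrt\mu$, as required.

It remains to prove that $\mu<\infty$ implies $\kappa_0>0$. By Theorem \ref{sectorthm} for $\D$, we have $Z_\tau\le2\sqrt\mu\,Z_\D\le2\sqrt\mu\,Z^2$. With $A=2\sqrt\mu\,e^{c/16}$, this gives $AZ(\beta/2)\le(AZ(\beta))^2$ for $\beta\le1$. Iterating, we obtain
\[
\log(AZ(\beta))\ge\lim_{j\to\infty}2^{-j}\log\big(AZ(2^{-j}\beta)\big)=\frac{\pi^2\ceff}{6\beta}.
\]
Since $\ceff=c$ by Proposition \ref{geom}, it follows that $\kappa_0\ge1/A$.
\end{proof}

\section{Outlook}\label{outlook}

Our argument does not show that irreducible sectors of infinite dimension satisfy the trace class condition. That part of the conjecture in \cite{MTW} remains open.

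Theorem \ref{cardy} is sharp as $\beta\to0$, but we do not know the best bound at a fixed temperature. A natural candidate is the partition function of $2c$ free Majorana fermions:
\[
Z(\beta)\overset{?}{\le}\prod_{n\ge1}\big(1+e^{-\beta(n-1/2)}\big)^{2c}.
\]
For the net of an even lattice of rank $r$, this would say that the theta function of the lattice is at most that of $\ZZ^r$. That is a case of a conjecture of Regev and Stephens-Davidowitz \cite{RSD}; see \cite{Kom} for partial results.

Finally, Section \ref{roots} applies to every simple unitary vertex operator algebra, whereas Sections \ref{cp} and \ref{energy} use the net. If every such algebra comes from a conformal net, as conjectured in \cite{CKLW}, then all of them obey Theorem \ref{cardy}. An algebraic proof of this bound would be evidence for that conjecture.

\end{document}
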